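\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newenvironment{rk}{\begin{quote}{\bf Remark} --}{\end{quote}}
\newenvironment{preuve}{\medbreak\noindent{\bf Proof~---}}{\hfill$\square$\medbreak}
\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\GL}{\operatorname{GL}}
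\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}

\title{\bfseries Modularity without Recursion for Optimal Towers over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Elkies conjectured that optimal recursive towers are modular. We prove a modularity theorem for towers which are not assumed to be recursive. Consider a tower over~$\FF_q$, of characteristic~$p$, which has a totally ramified point and whose steps have degrees dividing a fixed power of a prime~$\ell\neq p$. If its Galois closure reaches the Drinfeld-Vl\u{a}du\c{t} bound, then $q=p^2$ and the tower is $(X_0(\ell^k))_k$ up to a finite base change. The key result, valid without total ramification, is a criterion by which optimality forces a Galois group to be an $\ell$-adic Lie group.
\end{abstract}

\tableofcontents

\section*{Introduction}

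By a theorem of Drinfeld and Vl\u{a}du\c{t}~\cite{DV}, a curve of large genus~$g$ over~$\FF_q$ has at most $(\sqrt q-1+o(1))g$ rational points. For square~$q$, towers of modular curves reach this bound (Ihara~\cite{Ihara81}, Tsfasman-Vl\u{a}du\c{t}-Zink~\cite{TVZ}). Starting with Garcia and Stichtenoth~\cite{GS}, other optimal towers were built by iterating one explicit equation. These were then recognized as modular too, and Elkies~\cite{Elkies} suggested that this is the fate of every optimal recursive tower (see Beelen's survey~\cite{Beelen}). The tower $y^2=\frac{x^2+x}{3x-1}$ of Hallouin and Perret~\cite{HP} is a typical case. It came out of a computer search guided by a graph, and was identified with $(X_0(3\cdot2^n))_n$ only afterwards.

Behind Elkies' conjecture lies a wider question. Recursive or not, all known optimal sequences of curves come from modular ones, as pointed out in~\cite[\S1]{EHKPWZ}. Can modularity be deduced from the number of points alone? The converse theorems we know of assume much more. Viehweg and Zuo~\cite{VZ}, over~$\mathbb C$, start from a family of abelian varieties. Krishnamoorthy~\cite[Theorem~12.10]{Kr}, over~$\FF_q$, starts from a correspondence, an invariant local system of rank two, and a versality assumption. A general tower comes with no correspondence and no linear representation.

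\medskip

We answer this question positively for a large class of towers. Theorem~\ref{Main} states the following.

\begin{quote}\itshape
Let $\ell\neq p$ be a prime. Suppose that the degrees of the steps of a tower over~$\FF_q$ divide a fixed power of~$\ell$, that some point is totally ramified, and that the Galois closure of the tower is optimal. Then $q=p^2$ and, after a finite base change, the tower is the modular tower~$(X_0(\ell^k))_k$.
\end{quote}

The equations of the steps are arbitrary and may change at each floor. The steps need not be Galois, the base curve has any genus, and $p$ is any prime. The assumption on the Galois closure holds whenever optimality follows from the usual estimate for tame towers, which compares split points with branch points (Proposition~\ref{Usual}). In particular, that estimate can never produce an optimal tower of this kind over~$\FF_{p^4},\FF_{p^6},\dots$

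\medskip

Section~\ref{Background} fixes the notations and states three theorems, due to Lazard, Drinfeld and Ihara, on which we rely.

Section~\ref{Criteria} is the heart of the article. The explicit formula gives the Drinfeld-Vl\u{a}du\c{t} bound with a relative error $O(1/\log^2g)$. On the other hand, in an optimal Galois tower, a floor where an infinitely ramified tame point has ramification index only~$e$ exceeds this bound by a relative amount at least proportional to~$1/e$. Such a floor must then have degree $\exp(O(\sqrt e))$. This growth is slow enough to make the Galois group $\ell$-adic analytic (Theorem~\ref{Analytic}). The use of explicit formulas goes back to Serre and Oesterl\'e~\cite{Serre}, and to Ihara~\cite{Ihara83} for infinite Galois extensions. Bounding covers in terms of the width of a cusp is an idea we take from Calegari, Dimitrov and Tang~\cite{CDT}. Turning slow growth into linearity through Lazard's theory is familiar from the work of Lubotzky and Mann~\cite{LM}.

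In Section~\ref{Modularity}, the totally ramified point singles out a representation of rank two, to which Drinfeld's theorem attaches an abelian variety. We show that it can be replaced by the universal elliptic curve over a modular curve. This part is a characteristic~$p$ counterpart of the non-compact case of~\cite{VZ}. The cases which escape our method are listed in Section~\ref{Open}.

\section{Notations and known results}\label{Background}

Throughout, $q$ is a power of the prime~$p$, and $\ell\neq p$ is another prime. Curves are smooth, projective and absolutely irreducible over~$\FF_q$. Covers are finite and separable.

\subsection{Towers and Galois closures}

A {\em tower} is a sequence $(X_n)_{n\geq1}$ of curves with covers $X_{n+1}\to X_n$ of degree at least~$2$, called its {\em steps}. Its {\em Galois closure} is the Galois closure of $\bigcup_n\FF_q(X_n)$ over~$\FF_q(X_1)$.

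Let $K$ be the function field of a curve, and let $L/K$ be an infinite Galois extension with constant field~$\FF_q$. Let $Y$ be the curve of a finite Galois subextension, of degree~$n$. As $Y$ grows, $\sharp Y(\FF_q)/n$ does not increase and $(2g(Y)-2)/n$ does not decrease. We denote their limits by $\nu$ and~$\kappa$.

\begin{defi}
The extension $L/K$ is {\bfseries optimal} if $0<\kappa<\infty$ and $2\nu=(\sqrt q-1)\kappa$.
\end{defi}

This means that $g(Y)\to\infty$ and $\sharp Y(\FF_q)/g(Y)\to\sqrt q-1$. The property is preserved when $K$ is replaced by a finite extension inside~$L$.

\begin{defi}
An {\bfseries extremal triple} $(X,C,S)$ consists of a curve~$X$, a non-zero reduced effective divisor~$C$, and a non-empty set $S\subset X(\FF_q)$ disjoint from~$C$, such that
\begin{equation}\label{Extremal}
2\,\sharp S=(\sqrt q-1)\,(2g(X)-2+\deg C).
\end{equation}
A cover of~$X$ is {\bfseries admissible} if it is \'etale and if all points of~$S$ split totally in it.
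\end{defi}

Equality~\eqref{Extremal} forces $q$ to be a square. The pullback of an extremal triple by an admissible cover is extremal.

\begin{prop}\label{Usual}
Let $(X_1,C,S)$ be an extremal triple. Let $(X_n)$ be a tame tower, unramified outside~$C$, in which $S$ splits totally. Then its Galois closure is optimal.
\end{prop}

\begin{preuve}
The Galois closure is also tame, unramified outside~$C$ and split at~$S$. Hence $\nu\geq\sharp S>0$ and $\kappa\leq2g(X_1)-2+\deg C$. The Drinfeld-Vl\u{a}du\c{t} bound $2\nu\leq(\sqrt q-1)\kappa$ is thus an equality.
\end{preuve}

For instance, the tower of~\cite{HP} has quadratic steps and base curve~$\PP^1$. It is unramified outside six points, is totally ramified at~$0$, and has $2(p-1)$ split points over~$\FF_{p^2}$. So~\eqref{Extremal} holds.

\subsection{Theorems of Lazard, Drinfeld and Ihara}

Let $U$ be a finitely generated pro-$\ell$ group, and let $\mathfrak a$ be the augmentation ideal of~$\FF_\ell[[U]]$. The sets $D_m(U)=\{g\in U\mid g-1\in\mathfrak a^m\}$, for $m\geq1$, are open characteristic subgroups. If $m$ is a power of~$\ell$, then $g^m\in D_m(U)$ for all $g\in U$.

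\begin{theo}[{Lazard~\cite{Lazard}; see~\cite[Theorem~11.4]{DDMS}}]\label{Lazard}
If $D_m(U)=D_{m+1}(U)$ for some $m\geq1$, then $U$ is an $\ell$-adic Lie group.
\end{theo}

\begin{theo}[{Drinfeld; see~\cite[Theorem~2.1 and the remarks of \S2]{KP}}]\label{Drinfeld}
Let $\cV$ be an irreducible lisse $\overline{\QQ}_\ell$-sheaf of rank~$2$ on~$X\setminus C$, of determinant~$\overline{\QQ}_\ell(-1)$, with infinite local monodromy at some $P\in C$. Let $E$ be the number field generated by its Frobenius traces~$a_x$. Then there is an abelian scheme~$A$ over $X\setminus C$, of dimension~$[E:\QQ]$, with endomorphism algebra~$E$, totally degenerate at~$P$, whose relative~$H^1$ is
$$
\bigoplus_{\sigma:E\to\overline{\QQ}_\ell}\cV^\sigma .
$$
Here $\cV^\sigma$ has rank~$2$, determinant~$\overline{\QQ}_\ell(-1)$ and traces~$\sigma(a_x)$, the field $E$ acts on it through~$\sigma$, and $\cV$ is one of the~$\cV^\sigma$.
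\end{theo}

Let $N\geq3$ be prime to~$p$. Let $M_N$ be the group scheme $(\ZZ/N\ZZ)^2$ over~$\FF_{p^2}$ on which Frobenius acts by~$-p$, and fix an isomorphism $\bigwedge^2M_N\simeq\mu_N$. We denote by~$X(N)$ the compactified moduli curve, over~$\FF_{p^2}$, of elliptic curves~$\cE$ with a symplectic isomorphism $M_N\simeq\cE[N]$. Its supersingular points are rational.

\begin{theo}[Ihara~\cite{Ihara75}]\label{Ihara}
The curve $X(N)$ has no non-trivial connected \'etale cover in which all supersingular points split totally.
\end{theo}

\section{Growth and analyticity criteria}\label{Criteria}

The aim of this section is the following result.

\begin{theo}[analyticity criterion]\label{Analytic}
Let $L/K$ be an optimal Galois extension with group~$G$. Suppose that:
\begin{enumerate}
\item the composition factors of the finite quotients of~$G$ have bounded order;
\item the inertia group at some point~$P$ is an infinite pro-$\ell$ group.
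\end{enumerate}
Then $G$ is an $\ell$-adic Lie group, and its Lie algebra is perfect.
\end{theo}

Nothing is assumed about the ramification outside~$P$. The proof has an arithmetic half and a group theoretic half.

\subsection{A bound for the degree in terms of one ramification index}

\begin{prop}\label{Growth}
Let $L/K$ be an optimal Galois extension, and let $P$ be a point whose inertia group is tame and infinite. There is a constant~$c$ such that every finite Galois subextension, of degree~$n$ and of ramification index~$e$ at~$P$, satisfies
$$
(\log n)^2\leq c\,e.
$$
\end{prop}

\begin{preuve}
Let $Y$ be the corresponding curve. In Hurwitz's formula for $(2g(Y)-2)/n$, the contribution of each point does not decrease as $Y$ grows. That of~$P$ is $(1-1/e)\deg P$, and it tends to~$\deg P$. Therefore
\begin{equation}\label{Floor}
\sharp Y(\FF_q)\geq n\nu
\qquad\text{and}\qquad
g(Y)\leq1+\frac n2\Bigl(\kappa-\frac1e\Bigr).
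\end{equation}

Let $(c_k)_{k\geq1}$ be a finitely supported sequence of non-negative numbers such that $1+2\sum_kc_k\cos k\vartheta\geq0$ for all real~$\vartheta$. Put $\psi(t)=\sum_kc_kt^k$. The explicit formula~\cite{Serre} gives
\begin{equation}\label{Explicit}
\bigl(\sharp Y(\FF_q)-1\bigr)\,\psi(q^{-1/2})\leq g(Y)+\psi(q^{1/2}).
\end{equation}
Given an integer $M\geq1$, we take $b_j=\max(0,M-|j|)$ for $j\in\ZZ$, and
$$
c_k=\frac{\sum_jb_jb_{j+k}}{\|b\|^2},
\qquad\text{where}\qquad
\|b\|^2=\sum_jb_j^2=\frac{2M^3+M}{3}.
$$
This choice is allowed, since $1+2\sum_kc_k\cos k\vartheta=|\sum_jb_j\exp(ij\vartheta)|^2/\|b\|^2$. We have $0\leq c_k\leq1$, and $c_k=0$ for $k\geq2M$, so $\psi(q^{1/2})\leq2Mq^M$. The sequence $(b_{j+1}-b_j)_j$ has squared norm~$2M$. By the triangle inequality,
$$
2(1-c_k)\|b\|^2=\sum_j(b_{j+k}-b_j)^2\leq2Mk^2,
\qquad\text{hence}\qquad
1-c_k\leq\frac{3k^2}{2M^2}.
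$$
Put $\beta=\sum_{k\geq1}q^{-k/2}=1/(\sqrt q-1)$ and $\beta'=\frac32\sum_{k\geq1}k^2q^{-k/2}$. Then $\beta-\beta'/M^2\leq\psi(q^{-1/2})\leq\beta$, so~\eqref{Floor} and~\eqref{Explicit} yield
$$
n\nu\Bigl(\beta-\frac{\beta'}{M^2}\Bigr)-\beta
\leq1+\frac n2\Bigl(\kappa-\frac1e\Bigr)+2Mq^M.
$$
Optimality reads $\nu\beta=\kappa/2$. The main terms cancel, and there remains
$$
\frac1{2e}\leq\frac{\nu\beta'}{M^2}+\frac{1+\beta+2Mq^M}{n}.
$$
We may assume $n\geq q^2$. For $M=\lfloor\frac12\log_qn\rfloor$, the right hand side is $O(1/\log^2n)$.
\end{preuve}

\subsection{A group theoretic criterion}

\begin{lem}\label{Group}
Let $G$ be a profinite group having finitely many open normal subgroups of each index, and whose finite quotients have composition factors of order at most~$b$. Let $u\in G$ generate a pro-$\ell$ subgroup. Suppose that, for some constant~$c$ and every finite quotient~$\overline G$, the order~$e$ of~$u$ in~$\overline G$ satisfies
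\begin{equation}\label{Slow}
(\log\sharp\overline G)^2\leq c\,e.
\end{equation}
Then $G$ is an $\ell$-adic Lie group.
\end{lem}

\begin{preuve}
We first bound the quotients~$\overline G$ which act faithfully and primitively on a finite set. The socle of such a group is of one of two kinds. Implied constants depend only on $b$ and~$\ell$.
\begin{itemize}
\item It may be a product of $k$ non-abelian simple groups, with trivial centralizer. Then $\overline G$ acts faithfully by conjugation on the union of these groups, a set with at most $bk$ elements. As $e$ is a prime power, $e\leq bk$.
\item It may be $\FF_r^k$ for a prime $r\leq b$. Then $\overline G$ is a group of affine transformations, so it embeds in~$\GL_{k+1}(\FF_r)$. If $r=\ell$, then $u$ is unipotent and $e\leq\ell(k+1)$. If $r\neq\ell$, some eigenvalue of~$u$ is a primitive $e$-th root of unity, so the order of~$r$ modulo~$e$ is at most $k+1$. Since $r$ topologically generates an open subgroup of~$\ZZ_\ell^\times$, we get $e=O(k)$.
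\end{itemize}
In both cases $e=O(\log\sharp\overline G)$, and~\eqref{Slow} bounds~$\sharp\overline G$.

It follows that $G$ has finitely many maximal open subgroups. So its Frattini subgroup is open. Like every Frattini subgroup, it is pronilpotent. Its $\ell$-Sylow subgroup~$U$ is then normal in~$G$ and contains a positive power of~$u$. By~\eqref{Slow}, the finite quotients of~$G/U$ have bounded order, so $U$ is open. Having finitely many open subgroups of index~$\ell$, the pro-$\ell$ group~$U$ is finitely generated.

Now let $m$ be a power of~$\ell$. The order of~$u$ in the finite group $G/D_m(U)$ is at most $[G:U]\,m$. Hence~\eqref{Slow} gives
$$
\log\,[U:D_m(U)]\leq\sqrt{c\,[G:U]\,m}.
$$
If the groups $D_i(U)$ were all distinct, the left hand side would be at least $(m-1)\log\ell$, which is absurd for large~$m$. Theorem~\ref{Lazard} concludes.
\end{preuve}

\noindent{\bf Proof of Theorem~\ref{Analytic}~---}
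A Galois subextension of degree~$n$ has genus at most $1+n\kappa/2$. Over~$\FF_q$ there are finitely many curves of given genus, and finitely many morphisms of given degree between two curves. So $G$ has finitely many open normal subgroups of index~$n$. The inertia group at~$P$ is tame, hence isomorphic to~$\ZZ_\ell$. By Proposition~\ref{Growth}, Lemma~\ref{Group} applies to a generator~$u$ of this group, and $G$ is an $\ell$-adic Lie group.

If its Lie algebra were not perfect, an open subgroup of~$G$ would surject onto~$\ZZ_\ell$. By class field theory, the only $\ZZ_\ell$-extension of a function field over~$\FF_q$ is the constant one. This is impossible, since $L$ has constant field~$\FF_q$.\hfill$\square$

\section{Application to modularity}\label{Modularity}

\begin{theo}\label{Main}
Let $(X_n)_{n\geq1}$ be a tower over~$\FF_q$, and let $\ell\neq p$ be a prime. Suppose that:
\begin{enumerate}
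\item the degrees of the steps divide a fixed power of~$\ell$;
\item some point of~$X_1$ is totally ramified in every~$X_n$;
\item the Galois closure of the tower is optimal.
\end{enumerate}
Then $q=p^2$, and there are an integer $N\geq3$ prime to~$p$ and a cover $X(N)\to X_1$ such that, for suitable embeddings in a separable closure,
$$
\FF_q(X(N))\cdot\bigcup_n\FF_q(X_n)=\FF_q(X(N))\cdot\bigcup_k\FF_q(X_0(\ell^k)).
$$
In particular, every $X_n$ is covered by some modular curve~$X(N\ell^k)$.
\end{theo}

The proof takes four steps. We extract a representation of rank two from the tower (Section~\ref{RankTwo}). We study the abelian varieties attached to such representations (Section~\ref{Special}). We reduce to dimension one (Section~\ref{Descent}), and finally we recognize the universal elliptic curve (Section~\ref{End}).

\subsection{From the tower to a representation of rank two}\label{RankTwo}

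Let $L$ be the Galois closure of a tower as in Theorem~\ref{Main}. Let $G$ be its Galois group, and let $H$ be the closed subgroup fixing all the~$\FF_q(X_n)$.

\begin{prop}\label{Rep}
There are an open subgroup $G_0\subset G$, a representation $\rho:G_0\to\SL_2(\ZZ_\ell)$ with open image, and a line $D\subset\QQ_\ell^2$, with the following properties.
\begin{enumerate}
\item The stabilizer of~$D$ in~$G_0$ is $H\cap G_0$.
\item Let $X$ be the curve of~$L^{G_0}$, let $C$ be the set of its points ramified in~$L$, and let $S$ be the set of its rational points split in~$L$. Then $(X,C,S)$ is extremal.
\item All inertia groups act unipotently through~$\rho$, and at least one acts non-trivially.
\end{enumerate}
\end{prop}

\begin{preuve}
If the steps have degree at most~$\delta$, the composition factors of~$G$ have order at most~$\delta!$. Let $I$ be an inertia group at the totally ramified point. It acts transitively on the sheets of $X_n\to X_1$, whose number is a power of~$\ell$. The wild inertia, a normal pro-$p$ subgroup, therefore acts trivially, and $I$ acts through a cyclic group of order~$\deg(X_n\to X_1)$. Thus $I\simeq\ZZ_\ell$ and $G=IH$. By Theorem~\ref{Analytic}, $G$ is an $\ell$-adic Lie group with perfect Lie algebra~$\mathfrak g$.

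Put $\mathfrak h=\Lie H$. As $I$ acts transitively on the infinite compact manifold~$G/H$, we have $\mathfrak g=\mathfrak h\oplus\Lie I$. Let $\mathfrak n$ be the largest ideal of~$\mathfrak g$ contained in~$\mathfrak h$. Then $\mathfrak g/\mathfrak n$ is a transitive Lie algebra of formal vector fields on a line, so its dimension is at most~$3$ by a classical argument of Lie. Indeed, its graded algebra for the order of vanishing has a basis $\partial,x\partial,\dots,x^r\partial$, and $[x^2\partial,x^r\partial]=(r-2)x^{r+1}\partial$ forces $r\leq2$. Being perfect and non-zero, $\mathfrak g/\mathfrak n$ is simple of dimension~$3$. It has the subalgebra $\mathfrak h/\mathfrak n$ of dimension~$2$. Hence it is $\mathfrak{sl}_2(\QQ_\ell)$, and $\mathfrak h/\mathfrak n$ is the stabilizer of a line~$D$.

The map $\mathfrak g\to\mathfrak{sl}_2(\QQ_\ell)$ integrates to a representation~$\rho$ of an open subgroup~$G_0$. We shrink $G_0$ until it is a torsion free pro-$\ell$ group and $\rho\equiv1\pmod{\ell^2}$. The group $H$ and the stabilizer of~$D$ have the same Lie algebra, so we can also ensure point~1.

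The extension $L/L^{G_0}$ is tame and its inertia groups are trivial or infinite. Its invariants are therefore $\nu=\sharp S$ and $\kappa=2g(X)-2+\deg C$. In particular $C$ is finite, and point~2 follows. By Grothendieck's monodromy theorem, the eigenvalues of inertia are roots of unity. They are congruent to~$1$ modulo~$\ell^2$, hence equal to~$1$. Last, $\rho(I\cap G_0)$ is infinite because $\Lie I\not\subset\mathfrak n$.
\end{preuve}

\subsection{Abelian varieties over an extremal triple}\label{Special}

Let $(X,C,S)$ be an extremal triple, let $K=\FF_q(X)$, and let $K^s$ be a separable closure of~$K$.

\begin{defi}
An abelian variety $B$ over~$K$, of dimension $d\geq1$, is {\bfseries special} if:
\begin{enumerate}
\item its reduction is semistable everywhere, good outside~$C$, and totally degenerate at some point;
\item for every $s\in S$, the Frobenius endomorphism of~$B_s$ is~$-\sqrt q$.
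\end{enumerate}
\end{defi}

This property is stable under isogenies and admissible covers. A special variety is ordinary, because of the totally degenerate point. We recall two standard constructions.

\medbreak
\noindent{\bfseries The Serre-Tate class.~---}
Over~$K^s$, the group $B[p^\infty]$ is an extension of $T\otimes\QQ_p/\ZZ_p$ by $T'\otimes\mu_{p^\infty}$, where the Galois modules $T$ and~$T'$ are free of rank~$d$ over~$\ZZ_p$. By Kummer theory, this extension has a Galois invariant class
$$
\xi\in\Hom(T,T')\otimes_{\ZZ_p}\cK,
\qquad\text{where}\qquad
\cK=\varprojlim_n\,K^{s\times}/(K^{s\times})^{p^n}.
$$
The module $\cK$ is torsion free and $p$-adically separated, and $\dlog$ embeds $\cK/p$ into~$\Omega_{K^s}$. The forms $\dlog z$ are fixed by the Cartier operator. Hence such forms are independent over~$\overline{\FF}_p$ as soon as they are independent over~$\FF_p$.

Since $\Hom(\QQ_p/\ZZ_p,\mu_{p^\infty})=0$ over~$K^s$, the triples $(T,T',\xi)$ form a category equivalent to that of ordinary $p$-divisible groups over~$K^s$. We use this as follows.
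\begin{quote}
$(*)$\quad Let $U\subset T[1/p]$ and $U'\subset T'[1/p]$ be Galois stable lattices with $\xi\in\Hom(U,U')\otimes\cK$. Then $(U,U',\xi)$ is the triple of an abelian variety isogenous to~$B$ over~$K$.
\end{quote}
Indeed, after scaling we may assume $T\subset U$ and $T'\subset U'$. These inclusions define an isogeny of~$B[p^\infty]$, whose kernel is Galois stable and descends to~$K$.

\medbreak
\noindent{\bfseries The Hasse and Kodaira-Spencer maps.~---}
Let $\cL$ be the Lie algebra of the N\'eron model of~$B$, and let $\cW$ be the sheaf of invariant differentials on the N\'eron model of~$B^\vee$. Both are vector bundles of rank~$d$ on~$X$. The two Verschiebung morphisms and the Kodaira-Spencer map give
$$
h:\cW\to\cW^{(p)},\qquad h':\cL^{(p)}\to\cL,\qquad\theta:\cW\to\cL\otimes\Omega_X(C).
$$
Over~$K^s$ we have canonical identifications
$$
T/p=\{v\in\cW\mid h(v)=v^{(p)}\},
\qquad
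T'/p=\{f\in\cL\mid h'(f^{(p)})=f\}.
$$
These spaces span $\cW$ and~$\cL$, and with a suitable sign convention
\begin{equation}\label{KS}
\theta=\dlog\xi .
\end{equation}
For the logarithmic poles of~$\theta$ and for~\eqref{KS}, see~\cite[Chapter~III, \S9]{FC}; compare~\cite[Theorem~3.7.1]{Katz}. It is enough to check~\eqref{KS} at the totally degenerate point, where $\xi$ is the class of the period matrix.

\begin{prop}\label{Equality}
Let $B$ be special, and suppose that $\theta$ is generically bijective. Then:
\begin{enumerate}
\item $q=p^2$, the map $\theta$ is an isomorphism on~$X$, and $B$ has ordinary reduction outside $C\cup S$;
\item modulo~$p$, the class $\xi$ is a pure tensor $\varphi\otimes z$, with $\varphi:T/p\to T'/p$ bijective;
\item over some admissible cover, the Galois group acts by scalars on $T/p$ and on~$T'/p$.
\end{enumerate}
\end{prop}

\begin{preuve}
Point 1. Write $q=p^{2m}$ and $\kappa=\deg\Omega_X(C)>0$. For $s\in S$, the operators $F$ and~$V$ of the Dieudonn\'e module of~$B_s^\vee$ satisfy $F^{2m}=-p^m$, hence $F^m=-V^m$. Modulo~$p$, this module is an extension of $\cL_s$ by~$\cW_s$. The operator $F$ is zero on~$\cW_s$, and $V$ is zero on~$\cL_s$. So $V^m=0$ on~$\cW_s$ and $F^m=0$ on~$\cL_s$. These are the $m$-th iterates of $h$ and~$h'$ at~$s$. The kernels of $h$ and~$h'$ at~$s$ thus have dimension at least~$d/m$. Counting the zeroes of $\det h$, $\det h'$ and~$\det\theta$, we obtain
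$$
\frac{2d}{m}\,\sharp S\leq(p-1)(\deg\cW-\deg\cL)\leq(p-1)\,d\kappa.
$$
By~\eqref{Extremal}, this gives $p^m-1\leq m(p-1)$. So $m=1$, and both inequalities are equalities. Hence $\theta$ is an isomorphism, $h$ and~$h'$ vanish on~$S$, and their determinants have divisor exactly~$dS$.

\medskip

Point 2. Let $x$ be a point of~$X$ with local parameter~$t$. Put $\tau=t^{1/(p-1)}$ if $x\in S$, and $\tau=1$ otherwise. By point~1, we can write $h=\tau^{p-1}h_0$ and $h'=\tau^{p-1}h_0'$, with $h_0$ and~$h_0'$ invertible at~$x$. Over the strict henselization at~$x$, the solutions of $h_0(v)=v^{(p)}$ and of $h_0'(f^{(p)})=f$ form $\FF_p$-structures $T_0$ and~$T_0'$ on the free modules $\cW$ and~$\cL$. Moreover
\begin{equation}\label{Tau}
T/p=\tau\,T_0
\qquad\text{and}\qquad
T'/p=\tau^{-1}\,T_0'.
\end{equation}
Let $(\eta_{ij})$ be the matrix of~$\theta$ in bases of $T/p$ and~$T'/p$. By~\eqref{Tau}, the forms $\tau^{-2}\eta_{ij}$ are regular sections of~$\Omega_X(C)$ at~$x$.

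Choose a cover $\pi:Y\to X_{\overline{\FF}_p}$ over which these bases are defined. Each non-zero $\eta_{ij}$ is a section of~$\pi^*(\Omega_X(C))$ whose divisor is at least $\frac2{p-1}\pi^*S$. By~\eqref{Extremal} the degrees agree, so this is exactly its divisor. The $\eta_{ij}$ are therefore proportional over~$\overline{\FF}_p$. They are logarithmic by~\eqref{KS}, hence proportional over~$\FF_p$. This proves that $\xi\equiv\varphi\otimes z$, and $\varphi$ is bijective because $\theta$ is.

\medskip

Point 3. As $\varphi\otimes z$ is Galois invariant, $\varphi$ is equivariant up to scalars. It remains to show that the projective representation on~$T/p$ is unramified on~$X$, with trivial Frobenius at each $s\in S$. The Galois group multiplies~$\tau$ by elements of~$\FF_p^\times$. So~\eqref{Tau} proves the first claim, and reduces the second one to the action of Frobenius on~$T_0$. In the fibre at~$s$, this action is
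$$
v\longmapsto v^{(p^2)}=h_0^{(p)}h_0(v).
$$
We show that $h_0^{(p)}h_0$ is a scalar at~$s$ by differentiating the Hasse maps.

Near~$s$, let $\cH=H^1_{\mathrm{dR}}(B^\vee)$, an extension of $\cL$ by~$\cW$. Let $\nabla$ be the Gauss-Manin derivative along~$d/dt$. Then $\theta=\theta_0\,dt$, where $\theta_0:\cW\to\cL$ is induced by~$\nabla$. The maps $V:\cH\to\cW^{(p)}$ and $F:\cL^{(p)}\to\cH$ induce $h$ and~$h'$. They are horizontal, the Frobenius pullbacks being given their canonical connections. Since $h$ and~$h'$ vanish at~$s$, they also induce
$$
\overline V:\cL_s\to\cW_s^{(p)}
\qquad\text{and}\qquad
\overline F:\cL_s^{(p)}\to\cW_s .
$$
The relation $F=-V$ of point~1 gives $\overline V^{(p)}=-\overline F$.

For a section $w$ of~$\cW$, we differentiate $V(w)=t\,h_0(w)$ and find $h_0=\overline V\theta_0$ at~$s$. For a section $f$ of~$\cL$, write $F(f^{(p)})=w+ty$, where $w\in\cW$ and $y$ lifts~$h_0'(f^{(p)})$. This section is horizontal, so $h_0'=-\theta_0\overline F$ at~$s$. Finally, by point~2, at~$s$ the map $\theta_0$ is a constant $\lambda\in\overline{\FF}_p^\times$ times a map sending $T_0$ to~$T_0'$. Evaluating on~$T_0$, we deduce that $h_0'\theta_0^{(p)}h_0=\lambda^{p-1}\theta_0$. Altogether, at~$s$,
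$$
h_0^{(p)}h_0=\overline V^{(p)}\theta_0^{(p)}h_0=-\overline F\theta_0^{(p)}h_0=\theta_0^{-1}h_0'\theta_0^{(p)}h_0=\lambda^{p-1},
$$
which is a scalar.
\end{preuve}

\subsection{Reduction to an elliptic curve}\label{Descent}

We return to the triple $(X,C,S)$ and the representation~$\rho$ of Proposition~\ref{Rep}. Let $\cV$ be the twist of~$\rho$ by the character of~$\Gal(\overline{\FF}_q/\FF_q)$ sending the geometric Frobenius to~$-\sqrt q$. It satisfies the assumptions of Theorem~\ref{Drinfeld}, which provides a field~$E$ and an abelian variety~$A$.

This variety is special. Indeed, the local semisimplifications of the~$\cV^\sigma$ are compatible~\cite[Th\'eor\`eme~9.8]{Deligne}. So inertia acts unipotently on all of them, and $A$ is semistable. At $s\in S$, the Frobenius endomorphism of~$A_s$ is semisimple and its only eigenvalue is~$-\sqrt q$.

Each $a_x$ is the sum of a Weil number and its complex conjugate, so $E$ is totally real. We now apply Proposition~\ref{Equality} to infinitely many varieties isogenous to~$A$, each of which gives one more $p$-adic digit of~$\xi$.

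\begin{lem}\label{Traces}
We have $q=p^2$, and the traces of~$\cV$ become rational on some admissible cover.
\end{lem}

\begin{preuve}
Let $\OO$ be the maximal order of $E_p=E\otimes\QQ_p$. At the totally degenerate point, $T$ and~$T'$ are the $p$-adic completions of the period lattice and of the cocharacter lattice. Hence $T[1/p]$ and~$T'[1/p]$ are free of rank one over~$E_p$, and we identify both with~$E_p$. The Galois group acts on them by characters $\alpha$ and~$\alpha'$ with values in~$\OO^\times$. Since $E$ is totally real, polarizations are $E$-linear, and Cartier duality gives $\alpha'=\alpha^{-1}$.

The class $\xi$ is $E$-linear, so it lies in $E_p\otimes\cK$. A finite dimensional subspace of~$\cK[1/p]$ meets~$\cK$ in a saturated lattice. We can thus write
$$
\xi=\sum_{i=1}^ru_i\otimes z_i,
$$
where the $u_i\in E_p$ are independent over~$\QQ_p$, and the $z_i\in\cK$ are independent modulo~$p$. No non-zero element of~$E_p$ kills~$\xi$, because the valuation of the period matrix is non-degenerate. Changing the basis of~$T'[1/p]$, we may then assume that the~$u_i$ generate the unit ideal of~$\OO$.

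Consider an order $R\subset\OO$, and an admissible cover with absolute Galois group~$\Gamma$. Suppose that $R$ contains~$\alpha(\Gamma)$ and the~$u_i$, and that the $u_i$ generate the unit ideal of~$R$. By~$(*)$, the lattices $U=U'=R$ define a special variety~$A_R$ over this cover. By~\eqref{KS}, its map~$\theta$ is the multiplication by $\sum_iu_i\dlog z_i$ on $R\otimes K^s$. Its determinant is a product of factors $\sum_i\chi(u_i)\dlog z_i$, for ring morphisms $\chi:R\to\overline{\FF}_p$. None of these factors is zero, since the $\chi(u_i)$ do not all vanish and the $\dlog z_i$ are independent over~$\overline{\FF}_p$. So {\em Proposition~\ref{Equality} applies to~$A_R$}.

Take first $R=\OO$. We get $q=p^2$, and the $u_i$ span a line of~$\OO/p\OO$ over~$\FF_p$. One of them is then a unit of~$\OO$. Changing the basis again, we may assume $u_1=1$.

Put $R_k=\ZZ_p+p^k\OO$. We claim that, for every $k\geq0$, the order $R_k$ contains the~$u_i$, and contains $\alpha(\Gamma_k)$ for the group~$\Gamma_k$ of some admissible cover. This is clear for $k=0$. If it holds for~$k$, we apply Proposition~\ref{Equality} to~$A_{R_k}$. By point~2, the $u_i$ are proportional to $u_1=1$ in~$R_k/pR_k$. Hence they lie in $\ZZ_p+pR_k=R_{k+1}$. By point~3, the values of~$\alpha$ on a further admissible cover are scalars in~$R_k/pR_k$, so they also lie in~$R_{k+1}$. This proves the claim.

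As $\bigcap_kR_k=\ZZ_p$, we obtain $r=1$ and $\xi=1\otimes z_1$. The Galois invariance of~$\xi$ now shows that $\alpha'/\alpha=\alpha^{-2}$ takes its values in~$\ZZ_p^\times$.

Let $x\notin C\cup S$ be a closed point with residue field~$\FF_{q_x}$. The fibre $A_x$ is ordinary. Its Frobenius endomorphism is a root of $Z^2-a_xZ+q_x$, and it acts on~$T$ by $\alpha_x=\alpha(\mathrm{Frob}_x)$. Therefore
$$
a_x^2=\alpha_x^2+2q_x+q_x^2\alpha_x^{-2}\in E\cap\QQ_p=\QQ,
$$
the intersection being taken in~$E_p$. For $x\in S$ we have $a_x=-2p$. So the trace zero adjoint representation of each~$\cV^\sigma$ has the same traces $a_x^2/q_x-1$ as that of~$\cV$, which is irreducible. These representations are thus isomorphic. Since $\PGL_2\simeq\operatorname{SO}_3$, we get $\cV^\sigma\simeq\cV\otimes\varepsilon_\sigma$ for a character~$\varepsilon_\sigma$, and the determinants give $\varepsilon_\sigma^2=1$.

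The character $\varepsilon_\sigma$ is unramified on~$X$, since inertia is unipotent on both sheaves. It is trivial at~$S$, where both traces are~$-2p$. The $\varepsilon_\sigma$ thus cut out an admissible cover. There all the~$\cV^\sigma$ are isomorphic, so the traces are rational.
\end{preuve}

\subsection{End of the proof of Theorem~\ref{Main}}\label{End}

We replace $X$ by the cover of Lemma~\ref{Traces}. Theorem~\ref{Drinfeld} now gives a special elliptic curve~$\cE$ whose $H^1$ is~$\cV$. By~$(*)$, after an isogeny its class~$\xi$ is non-zero modulo~$p$, so that $\theta\neq0$. By Proposition~\ref{Equality}, the map $\theta$ is an isomorphism, and $S$ is exactly the supersingular locus. In particular $\theta$ has a pole at every point of~$C$. The reduction at such a point is then multiplicative, and the order of the pole of~$j(\cE)$, being the residue of~$\theta$ up to sign, is prime to~$p$.

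Fix $N_0\geq3$ prime to~$p$. Let $Y$ be a compactified component of the scheme of symplectic isomorphisms $M_{N_0}\simeq\cE[N_0]$ over $X\setminus C$. The cover $Y\to X$ is tame and \'etale outside~$C$. The set $S$ splits in it, because Frobenius acts by~$-p$ on~$\cE_s[N_0]$. Consider the classifying map $Y\to X(N_0)$.
\begin{itemize}
\item It is \'etale outside the cusps, since $\theta$ is an isomorphism.
\item It is tame at the cusps, since the poles of~$j(\cE)$ on~$Y$ have orders prime to~$p$.
\item It splits the supersingular points, since their preimages lie above~$S$.
\end{itemize}
For a multiple $N$ of~$N_0$ prime to~$p$, the cover $X(N)\to X(N_0)$ has ramification index $N/N_0$ at each cusp. By Abhyankar's lemma, if $N$ is divisible enough, the normalized pullback of~$Y$ to~$X(N)$ is \'etale. By Theorem~\ref{Ihara}, it is a union of copies of~$X(N)$. We thus obtain covers
$$
X(N)\longrightarrow Y\longrightarrow X\longrightarrow X_1,
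$$
and $\cE$ pulls back to the universal elliptic curve on~$X(N)$.

Let $\Gamma$ be the absolute Galois group of $K_N=\FF_q(X(N))$. Up to a twist by a character, $\rho$ is the representation of~$\Gamma$ on the rational $\ell$-adic Tate module of~$\cE$. The line~$D$ of Proposition~\ref{Rep} therefore defines nested cyclic subgroups $Z_k\subset\cE$ of order~$\ell^k$. By point~1 of that proposition, an element of~$\Gamma$ fixes all the fields $\FF_q(X_n)$ if and only if it stabilizes all the~$Z_k$. The field of definition of~$Z_k$ over~$K_N$ is $K_N\cdot\FF_q(X_0(\ell^k))$, so Galois theory gives the announced equality. Finally, each $Z_k$ is defined over the function field of~$X(N\ell^k)$, which proves the last assertion.\hfill$\square$

\subsection{Remaining questions}\label{Open}

Theorem~\ref{Main} removes the recursion from Elkies' conjecture, but it does not prove this conjecture in full. We do not know whether the optimality of the tower itself would be enough in place of that of its Galois closure. Lemma~\ref{Group} uses that the inertia group involves a single prime, so steps of degree~$6$ are not covered. Proposition~\ref{Growth} needs an infinite tame inertia group, so it says nothing about \'etale towers or Artin-Schreier towers.

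Without a totally ramified point, Theorem~\ref{Analytic} still produces an $\ell$-adic Lie group. We expect its Lie algebra to be always $\mathfrak{sl}_2(\QQ_\ell)$, but we have not been able to exclude simple factors of higher rank.

\end{document}
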